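# The number of values of Carmichael's function, and shifted-prime divisors in an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of values of Carmichael's function up to $x$ has order $x(\log x)^{-\delta}(\log\log x)^{-1/2}$, where $\delta=0.08607\ldots$. The same holds for the number of distinct denominators among the first $x$ Bernoulli numbers. We also prove the conjecture of Abi Abdallah, Kovaleva, Schlitt and Tardy on integers with a shifted-prime divisor in a given interval. All results are unconditional.

## 1. Introduction

The letters $p,q,\ell$ denote primes. Put
$$Q(t)=t\log t-t+1,\qquad \delta=Q(1/\log 2)=1-\frac{1+\log\log 2}{\log 2}.$$

### Carmichael's function and Bernoulli numbers

Let $\lambda(n)$ be the exponent of $(\mathbb Z/n\mathbb Z)^\times$, and let $V_\lambda(x)$ count the values of $\lambda$ in $[1,x]$. Let $F(x)$ be the number of distinct denominators of the Bernoulli numbers $B_n$ with $n$ even and $2\le n\le x$. By the von Staudt–Clausen theorem, this is also the number of their distinct fractional parts, and $B_n$ has denominator $\prod_{p-1\mid n}p$. Hence $F(x)$ counts the even $n\le x$ with
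$$n=\operatorname{lcm}\{p-1:\ p-1\mid n\}.\tag{1}$$
Such an $n$ equals $\lambda(\prod_{p-1\mid n}p)$, so $F(x)\le V_\lambda(x)$.

Erdős and Wagstaff [EW] began the study of integers with a large shifted-prime divisor in order to understand these fractional parts. Erdős, Pomerance and Schmutz [EPS] proved that $V_\lambda(x)\ll x/(\log x)^c$ for some $c>0$. The best previous result is
$$V_\lambda(x)=x/(\log x)^{\delta+o(1)}.$$
The upper bound is due to Luca and Pomerance [LP], and the lower bound to Ford, Luca and Pomerance [FLP]. The order of magnitude remained unknown; see [PP, §5]. Pomerance and Wagstaff [PW] deduced the same estimate for $F(x)$. They also observed that $F(x)(\log x)^\delta(\log\log x)^{1/2}/x$ is close to $0.48$ for $x=10^5,\dots,10^9$.

**Theorem 1.** *For $x\ge 3$,*
$$V_\lambda(x)\asymp F(x)\asymp \frac{x}{(\log x)^{\delta}(\log\log x)^{1/2}}.$$
*Moreover, uniformly for $h\ge0$, the proportion of values $n\le x$ of $\lambda$ with $|\omega(n)-\log\log x/\log 2|\ge h$ is $O\big((3/4)^h+(\log x)^{-9/10}\big)$.*

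### Shifted-prime divisors in an interval

For $3\le y<z\le x$, let $H^*(x,y,z)$ count the $n\le x$ divisible by $p-1$ for some $p\in(y,z]$. Ford [F2], improving on McNew, Pollack and Pomerance [MPP], found its order when $z=x$. Abi Abdallah, Kovaleva, Schlitt and Tardy [AKST] treated general $z$. Their parameters are
$$z'=\min(z,x/y),\qquad \gamma=\frac{\log\log z-\log\log(z/y)}{\log\log z'},\qquad \lambda_0=\log\frac{\log z'}{\log (z/y)}.$$
When $\gamma\to0$ and $\lambda_0\to\infty$, their upper and lower bounds differ by a factor $\exp\big(C_\varepsilon\min(\gamma^{-2},1+\lambda_0)^{1/2+\varepsilon}\big)$. Their Conjecture 1 predicts the true order, and we prove it.

**Theorem 2.** *Uniformly for $\gamma\le 1/100$, $\lambda_0\ge3$ and sufficiently large $z'$,*
$$H^*(x,y,z)\asymp \frac{x}{(\log z')^{Q((1+\gamma)/\log 2)}(\log\log z')^{1/2}}\left(\gamma+\frac1{\sqrt{1+\lambda_0}}\right).$$

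For $\lambda_0<3$ the last factor is of order $1$, and the estimate is [AKST, Theorem 1.1(iv)]. In that range a condition such as $z\le y^2$ must be understood; it is automatic when $\lambda_0\ge3$. We use no results of [AKST]. We do not obtain asymptotic formulas in either theorem.

### Method

A squarefree $n$ satisfies (1) when each of its prime factors is *covered*, meaning that it divides some shifted prime $p-1\mid n$. In [FLP] this is arranged with a fixed number of shifted primes, which loses a small power of $\log x$.

We instead reveal the prime factors of $n$ in blocks, from smallest to largest. At certain zeros of an associated random walk, the next block has a fixed positive probability of creating a shifted prime that covers half of the uncovered primes. The walk returns to zero often enough that only $O(1)$ primes remain uncovered. One last shifted prime covers them all, so only a constant factor is lost.

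Revealing primes scale by scale is in the spirit of Maier and Tenenbaum [MT]. Sieving for primes $dm+1$ with $m$ free of small prime factors follows [FLP]. The upper bound in Theorem 1 refines the arguments of [LP, MPP]. In Theorem 2, the random-walk barrier and the factorization $n=aqb$ are adapted from Ford [F1].

## 2. Notation and standard tools

We write $P^+(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$, and $\omega(n)$ for the number of distinct prime factors. The set of divisors of $n$ is $\operatorname{Div}(n)$, and $\tau(n)$ is its size. Put
$$f(n)=\sum_{d\mid n}\frac d{\varphi(d)}.$$
This function is multiplicative, with $f(p^\nu)=1+\nu p/(p-1)$. Throughout, $W$ is a large parameter and $L=\log W$.

Besides Mertens' estimates and the Brun–Titchmarsh inequality, we use the following results.

**Upper-bound sieve** (see [F2, §4]). If $\nu(\ell)\le3$ classes are removed modulo each $\ell\le\sqrt Z$, then $O\big(Z\exp(-\sum_{\ell\le \sqrt Z}\nu(\ell)/\ell)\big)$ integers in $[1,Z]$ remain. In particular, for $2\le Y\le Z$ and $d\ge1$,
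$$\#\{b\le Z:P^-(b)>Y\}\ll \frac Z{\log Y},\tag{2}$$
$$\#\{b\le Z:P^-(b)>Y,\ db+1\text{ prime}\}\ll\frac d{\varphi(d)}\frac Z{\log Y\log Z},\tag{3}$$
$$\#\{q\le Z: dq+1\text{ prime}\}\ll\frac d{\varphi(d)}\frac Z{(\log Z)^2}.\tag{4}$$
The reverse of (2) holds when $Z\ge2Y$.

**Fundamental lemma** [IK, Lemma 6.3]. Suppose that a finite set of integers contains $Xg(e)+r(e)$ multiples of each squarefree $e$, where $g$ is multiplicative and $0\le g(\ell)\le\min(1/2,1/(\ell-1))$. If $\log D/\log Y$ exceeds an absolute constant, then the number of its elements with no prime factor $\le Y$ is
$$\vartheta X\prod_{\ell\le Y}(1-g(\ell))+O\Big(\sum_{e\le D}|r(e)|\Big)\quad\text{for some }\vartheta\in[1/2,2].$$

**Bombieri–Vinogradov theorem** (in the form [FLP, Corollary 1]). With $E^*(X;r)=\max_{t\le X}|\pi(t;r,1)-\operatorname{li}(t)/\varphi(r)|$,
$$\sum_{r\le X^{1/3}}\tau(r)E^*(X;r)\ll_A X(\log X)^{-A}.\tag{5}$$

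**Two classical counts** (see [T]). We have
$$\#\{n\le x:P^+(n)\le Y\}\ll x\exp\Big(-\frac{\log x}{2\log Y}\Big),\tag{6}$$
$$\#\{n\le x:\omega(n)=k\}\ll\frac{x}{\log x}\frac{(\log\log x+O(1))^{k-1}}{(k-1)!}.\tag{7}$$

## 3. Creating one shifted-prime divisor

For a finite nonempty set $\mathcal D$ of positive integers, define
$$\sigma(\mathcal D)=\sum_{\ell\le W^2}\frac{\log \ell}{\ell}\cdot\frac{\#\{(d,d')\in\mathcal D^2:\ d\equiv d'\not\equiv0\ (\mathrm{mod}\ \ell)\}}{|\mathcal D|^2}.$$
If $\emptyset\ne\mathcal D'\subset\mathcal D$, and if the products $d_1d_2$ with $d_i\in\mathcal D_i$ are distinct, then
$$\sigma(\mathcal D')\le (|\mathcal D|/|\mathcal D'|)^2\sigma(\mathcal D),\qquad \sigma(\mathcal D_1\mathcal D_2)\le\sigma(\mathcal D_1).\tag{8}$$
The first inequality is immediate. For the second, fix the two factors from $\mathcal D_2$ and apply Cauchy–Schwarz to the distribution of $\mathcal D_1$ on the nonzero classes modulo $\ell$.

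**Lemma 1.** *There is an absolute constant $K\ge16$, a power of $2$, and for each large $W$ a set $\mathcal E\subset\mathbb N$ with $\sum_{d\in\mathcal E}1/d\ll W^{-10}$, such that the following holds. Let $M$ be a power of $2$, and suppose that*
$$\log Y\ge\sqrt W,\qquad M\ge Y^K,\qquad \log M\le W^2.$$
*Let $\mathcal D$ be a nonempty set of even integers in $[1,Y]\setminus\mathcal E$. Then the number of squarefree $m\in(M,2M]$ with $P^-(m)>Y$ such that $dm+1$ is prime for some $d\in\mathcal D$ is*
$$\gg\frac M{\log Y}\Big(1+\sigma(\mathcal D)+\frac{\log M}{|\mathcal D|}\Big)^{-1}.$$

*Proof.* Let $d\le M^{1/10}$ be even. The set of $m\in(M,2M]$ with $dm+1$ prime contains $X_dg_d(e)+r_d(e)$ multiples of $e$, where
$$X_d=\frac{\operatorname{li}(2dM+1)-\operatorname{li}(dM+1)}{\varphi(d)},\qquad g_d(e)=\frac{\varphi(d)}{\varphi(de)},\qquad |r_d(e)|\le2E^*(2dM+1;de).$$
Let $\mathcal E_M$ consist of those $d$ for which $\sum_{e\le M^{1/5}}|r_d(e)|>M/(\log M)^3$. Applying (5) with $A=40$ to each dyadic range of $d$ gives $\sum_{d\in\mathcal E_M}1/d\ll(\log M)^{-36}$. Let $\mathcal E$ be the union of the $\mathcal E_M$ over all powers of two with $\log M\ge\sqrt W$. It has the required reciprocal sum.

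Let $\mathcal M$ be the set of squarefree $m\in(M,2M]$ with $P^-(m)>Y$. Here squarefreeness excludes only $O(M/Y)$ integers, which is negligible. For large $K$ and $d\in\mathcal D$, the fundamental lemma therefore gives
$$\#\{m\in\mathcal M:dm+1\text{ prime}\}\asymp\frac d{\varphi(d)}\frac M{\log Y\log M}.\tag{9}$$

For distinct $d,d'\in\mathcal D$, let $\mathcal P$ be the set of $\ell$ with $d\equiv d'\not\equiv0\pmod \ell$. The upper-bound sieve, with
$$\nu(\ell)=1_{\ell\le Y}+1_{\ell\nmid d}+1_{\ell\nmid d'}-1_{\ell\in\mathcal P},$$
gives
$$\#\{m\in\mathcal M:dm+1,\ d'm+1\text{ prime}\}\ll\frac{dd'}{\varphi(d)\varphi(d')}\frac{M}{\log Y(\log M)^2}\exp\Big(\sum_{\ell\in\mathcal P}\frac1\ell\Big).\tag{10}$$
Put $s=\sum_{\ell\in\mathcal P}(\log\ell)/\ell$. Splitting at $\ell=\exp(1+s)$ shows that the last factor in (10) is $O(1+s)$. The primes $\ell>W^2$ contribute at most $W^{-2}\log|d-d'|\le1$ to $s$.

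Now let $\xi=|\mathcal D|/\log M$ and
$$\rho(m)=\sum_{d\in\mathcal D}\frac{\varphi(d)}d1_{dm+1\text{ prime}}.$$
By (9) and (10),
$$\sum_{m\in\mathcal M}\rho(m)\asymp\frac{M\xi}{\log Y},\qquad \sum_{m\in\mathcal M}\rho(m)^2\ll\frac M{\log Y}\big(\xi+\xi^2(1+\sigma(\mathcal D))\big).$$
Cauchy–Schwarz completes the proof. ∎

Call $a$ **clean** if no divisor of $2a$ lies in $\mathcal E$. Then
$$\sum_{\substack{P^+(a)\le\exp(W)\\ a\text{ not clean}}}\frac1a\le2\sum_{d\in\mathcal E}\frac1d\prod_{p\le\exp(W)}\Big(1-\frac1p\Big)^{-1}\ll W^{-9}.\tag{11}$$

## 4. Integers with a prescribed profile

Given a constant $B\ge2$ and a number $Y_0$, put
$$\log Y_i=B^{-i}\log Y_0,\qquad J=\lfloor L/(3\log B)\rfloor.$$
For $1\le i\le J$, **block** $i$ is the set of primes in $(Y_i,Y_{i-1}]$. Thus larger indices correspond to smaller primes.

Suppose that $P^+(a)\le Y_0$. Let $a_i$ be the largest divisor of $a$ with no prime factor above $Y_i$. The **profile** of $a$ is $\mathbf k=(k_1,\dots,k_J)$, where $k_i$ counts its prime factors in block $i$. Write $N_i=k_1+\dots+k_i$.

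Given $\kappa\in[1,2]$, put $\mu=\kappa\log B$. The **weight** of a profile is its probability under independent Poisson variables of mean $\mu$:
$$w(\mathbf k)=\prod_{i\le J}\exp(-\mu)\frac{\mu^{k_i}}{k_i!}.$$
If $h=L-J\log B+O(1)$ and $k\ge N_J$, then
$$\frac{h^{k-N_J}}{(k-N_J)!}\prod_{i\le J}\frac{(\log B)^{k_i}}{k_i!}\asymp\kappa^{-k}W^\kappa\,w(\mathbf k)\,\mathbb P\big(\operatorname{Poisson}(\kappa h)=k-N_J\big).\tag{12}$$

For the rest of this section, let $\log Y_0=cW$ with a constant $c\in(0,1]$, and let $k=\lfloor\kappa L\rfloor$. Given a constant $C$, call a profile **balanced** if $|N_J-\mu J|\le C\sqrt L$.

For a balanced profile, define a random odd integer $a$ as follows. Choose $k_i$ primes from each block $i$, and $k_*=k-N_J$ primes from $(1000,Y_J]$. All choices are independent, with probabilities proportional to $1/p$. Let $a$ be the product of these $k$ primes, and let $\mathbb P_{\mathbf k}$ denote its law.

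Call $a$ **regular** if it is squarefree and $\sigma(\operatorname{Div}(a_J))\le C_0$, where $C_0$ is a large absolute constant.

**Lemma 2.** *Let $W$ be large in terms of $B,c,C$, and let $\mathbf k$ be balanced. Then $a$ is regular with probability at least $0.9$. Each squarefree value $n$ of $a$ satisfies*
$$\frac1n\asymp_{B,c,C} W^{1-Q(\kappa)}L^{-1/2}\,w(\mathbf k)\,\mathbb P_{\mathbf k}(a=n).\tag{13}$$

*Proof.* The reciprocal sum of the primes in block $i$ is $h_i=\log B+O(W^{-2/3})$. For $(1000,Y_J]$ it is
$$h_*=L-J\log B+O(1)=2L/3+O(1).$$
Balance gives $k_*=\kappa h_*+O(\sqrt L)$. Since
$$\mathbb P_{\mathbf k}(a=n)=\frac1n\,\frac{k_*!}{h_*^{k_*}}\prod_{i\le J}\frac{k_i!}{h_i^{k_i}},$$
(13) follows from (12) and Stirling's formula.

The probability of a repeated prime is at most
$$\binom{k_*}2h_*^{-2}\sum_{p>1000}p^{-2}+o(1)<0.01.$$

Next take two different subsets of the $k_*$ choices from $(1000,Y_J]$. Fix all the choices except one in their symmetric difference. For the two products to be congruent and nonzero modulo $\ell$, the remaining prime must lie in one reduced class. By Brun–Titchmarsh, this has probability $\ll(1+L/\ell)/L$. Consequently
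$$\mathbb E\big[\sigma(\operatorname{Div}(a_J));\ a\text{ squarefree}\big]\ll\sum_{\ell\le W^2}\frac{\log\ell}\ell\Big(2^{-k_*}+\frac1L+\frac1\ell\Big)\ll1,$$
with an absolute constant. Apply Markov's inequality. ∎

## 5. The lower bound in Theorem 1

Take
$$W=\log x,\qquad \kappa=1/\log2,\qquad B=4K,\qquad Y_0=x^{1/B}.$$
Then $\mu$ is an integer, $2^\mu=B$, and $2^k\asymp W$ for $k=\lfloor\kappa L\rfloor$.

### Step 1: choosing the profiles

Let $k_1,k_2,\dots$ be an infinite sequence of independent Poisson variables of mean $\mu$.

- An index $i\ge0$ is **light** if $k_{i+h}<h$ for every $h\ge1$.
- An index $i\ge1$ is **active** if it is light, $k_i=B$, and $N_{i-1}=\mu(i-1)$.

An index is light with probability $c_0=\prod_{h\ge1}\mathbb P(k_1<h)>0$. Let $A(i)$ count the active indices smaller than $i$.

*Claim. Almost surely, $A(i)\ge i^{1/4}$ for all large $i$.*

Let $0=t_0<t_1<\cdots$ be the zeros of the walk $N_i-\mu i$. Decomposing according to the last zero up to time $n$ gives
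$$1=\sum_{j=0}^n\mathbb P(N_j=\mu j)\,\mathbb P(t_1>n-j)\gg\sqrt n\ \mathbb P(t_1>n).$$
Hence $\mathbb E\,t_1^{1/3}<\infty$. The excursions between zeros are independent and identically distributed. By the strong law, almost surely
$$t_r^{1/3}\le\sum_{j\le r}(t_j-t_{j-1})^{1/3}=O(r).$$
The event that $t_r+1$ is active is a fixed function of the sequence of excursions after $t_r$. Its probability is $c_0\mathbb P(k_1=B)>0$. By the ergodic theorem, it almost surely holds for a set of $r$ of positive density. Since $t_r=O(r^3)$, the claim follows.

By the claim and Chebyshev's inequality, there is an absolute constant $C$ such that, with probability at least $c_0/2$,
$$0\text{ is light},\qquad A(i)\ge i^{1/4}\ \text{ for all } i\ge C,\qquad |N_J-\mu J|\le C\sqrt L.\tag{14}$$
Fix a sequence satisfying (14). Let $a$ be the random integer attached to its first $J$ terms, and put $J'=\lfloor J/2\rfloor$.

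If $i\le J'$ is light, then
$$\log(2a_i)\le\log Y_i\sum_{h\ge1}(h-1)B^{1-h}+k\log Y_J+\log2\le\log Y_i.\tag{15}$$
If $i\le J'$ is active and $a_i$ is squarefree, then
$$\tau(a_i)=2^{k-N_i}\asymp WB^{-i}\asymp\log Y_i.\tag{16}$$

### Step 2: halving the uncovered set

Let $U(b)$ be the set of prime factors of $b$ that divide no shifted prime $p-1\mid2b$. Let $G_i$ be the event that $a_i$ is regular and clean. It depends only on $a_i$, and $G_{i-1}\subset G_i$. Put
$$u_i=\mathbb E\big[|U(a_i)|;\ G_i\big].$$
A covered prime stays covered when further primes are added, so $u_{i-1}\le u_i+k_i$. We show that there is an absolute constant $\theta\in(0,1)$ with
$$u_{i-1}\le\theta u_i+k_i\qquad\text{for every active }i\le J'.\tag{17}$$

Condition on a value of $a_i$ satisfying $G_i$. Let $\mathcal D$ consist of the numbers $2d$, where $d\mid a_i$ and $d$ is divisible by at least half of the primes in $U(a_i)$. Pairing $d$ with $a_i/d$ shows that $|\mathcal D|\ge\tau(a_i)/2$. By (8), (15) and (16),
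$$\sigma(\mathcal D)\le4C_0,\qquad \mathcal D\subset[1,Y_i]\setminus\mathcal E,\qquad |\mathcal D|\gg\log Y_i.$$

Apply Lemma 1 with $Y=Y_i$ to every power of two $M\in[Y_i^K,Y_i^{2K}]$. We obtain a set $\mathcal M$ of squarefree integers with $\sum_{m\in\mathcal M}1/m\gg1$, such that for each $m\in\mathcal M$ some $2d\in\mathcal D$ makes $2dm+1$ prime. Each $m\in\mathcal M$ is a product of fewer than $B$ primes, all from block $i$. By the pigeonhole principle, some $r<B$ satisfies
$$\sum_{m\in\mathcal M,\ \omega(m)=r}\frac1m\gg1.$$

Now reveal the $k_i=B$ primes chosen from block $i$. They are independent of $a_i$. The product of the first $r$ of them lies in $\mathcal M$ with probability
$$\frac{r!}{h_i^r}\sum_{m\in\mathcal M,\ \omega(m)=r}\frac1m\ge c_1,$$
where $c_1>0$ is absolute. When this happens, a shifted prime $2dm\mid2a_{i-1}$ covers at least half of $U(a_i)$. This proves (17) with $\theta=1-c_1/2$.

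Iterate from $u_{J'}\le k$. Since $0$ is light, $k_i<i$ for all $i$. So (14) gives
$$u_0\le\sum_{i\le J'}i\,\theta^{A(i)}+k\,\theta^{A(J'+1)}\ll1.$$
By Markov's inequality and Lemma 2, there is an absolute constant $C_1$ such that, with probability at least $0.8$, $a$ is regular and either is not clean or satisfies $|U(a)|\le C_1$.

Sum (13) over these $a$ and over the profiles arising from (14), whose total weight is at least $c_0/2$. Then remove the integers that are not clean, using (11). We obtain a set $\mathcal A$ of odd, regular, clean integers with
$$2a\le Y_0,\quad \omega(a)=k,\quad |U(a)|\le C_1\quad(a\in\mathcal A),\qquad \sum_{a\in\mathcal A}\frac1a\gg W^{1-\delta}L^{-1/2}.\tag{18}$$

### Step 3: the last shifted prime

For $a\in\mathcal A$, let $\mathcal D$ consist of the numbers $2d$, where $d\mid a$ and $d$ is divisible by every prime in $U(a)$. Then $|\mathcal D|\ge2^{k-C_1}\gg W$, and $\sigma(\mathcal D)\le4^{C_1}C_0$ by (8).

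Apply Lemma 1 with $Y=Y_0$ and with $M$ the power of two in $(x/(8a),x/(4a)]$. It gives $\gg x/(aW)$ squarefree integers $m\le x/(2a)$ with $P^-(m)>Y_0$ and with $2dm+1$ prime for some $2d\in\mathcal D$.

The integer $n=2am$ is squarefree. The shifted prime $2dm$ covers $2$, the prime factors of $m$, and all of $U(a)$. The other prime factors of $a$ were already covered. Thus $n$ satisfies (1). Since $n$ determines $a$ and $m$, (18) gives
$$F(x)\gg\frac xW\sum_{a\in\mathcal A}\frac1a\gg xW^{-\delta}L^{-1/2}.\qquad∎$$

## 6. The upper bound in Theorem 1

Again let $W=\log x$. Let $n\le x$ be a value of $\lambda$, and put $q=P^+(n)$. By (6), apart from $O(x/W)$ exceptions we have
$$n>x^{3/4},\qquad q>x^{1/(2L)},\qquad q^2\nmid n,\qquad q(q-1)\nmid n.$$
The number $n$ is a least common multiple of numbers $p^{\nu-1}(p-1)$ and a power of $2$. Hence $q\mid p-1\mid n$ for some $p$. In other words, $n=aq$ and $dq+1$ is prime for some $d\mid a$.

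Suppose that $\omega(n)=k$ and $x^{1/(v+1)}<q\le x^{1/v}$, where $v$ is an integer with $1\le v<2L$. Since $x/a\ge q$, (4) shows that each $a$ admits $\ll f(a)xv^2/(aW^2)$ choices of $q$.

For $v\ge4$ we have $a>x^{1/2}$. So in all cases $1\ll\exp(-v/2)a^{v/W}$. Furthermore,
$$\sum_{\substack{P^+(a)\le x^{1/v}\\ \omega(a)=k-1}}\frac{f(a)}{a^{1-v/W}}\le\frac1{(k-1)!}\Big(\sum_{p\le x^{1/v}}\sum_{\nu\ge1}\frac{f(p^\nu)}{p^{\nu(1-v/W)}}\Big)^{k-1}\le\frac{(2L+O(1))^{k-1}}{(k-1)!},$$
because $v/W\le1/10$ and $p^{v/W}=1+O(v(\log p)/W)$ in this range.

Sum over $v$, and also use (7). The number of nonexceptional values with $\omega(n)=k$ is
$$\ll\frac{x}{W(k-1)!}\min\Big\{(L+O(1))^{k-1},\ \frac{(2L+O(1))^{k-1}}W\Big\}.$$
At $k=\lfloor L/\log2\rfloor$ both bounds are of order $xW^{-\delta}L^{-1/2}$. Each step upward from there multiplies the first by at most $\log2+o(1)<3/4$. Each step downward multiplies the second by at most $1/(2\log2)+o(1)<3/4$. The count is therefore
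$$\ll xW^{-\delta}L^{-1/2}(3/4)^{|k-L/\log 2|}.$$
Together with Section 5, this proves all of Theorem 1. ∎

## 7. A random-walk lemma

Let $0\le\gamma\le1/100$, and let $k_1,k_2,\dots$ be independent Poisson variables of mean $\mu=1+\gamma$. Put
$$S_i=N_i-i,\qquad R_i=1+\sum_{h\ge1}2^{-h}k_{i+h},\qquad \beta_t=\gamma+(t+1)^{-1/2}.$$

**Lemma 3.** *There is an absolute constant $C$ such that, uniformly for $J\ge I\ge1$,*
$$\mathbb E\Big[R_0^5\min_{0\le i\le I}(2^{S_i}R_i)^{1/4}\Big]\ll\beta_I,\tag{19}$$
$$\mathbb P\Big(R_0\le C,\ \ \sum_{i=0}^I2^{-S_i}\le C,\ \ |N_J-\mu J|\le C\sqrt J\Big)\gg\beta_I.\tag{20}$$

*Proof.* Let $T_s$ be the first time at which $S_i=-s$, with $T_0=0$. The steps are at least $-1$, so $T_s$ is distributed as a sum of $s$ independent copies of $T_1$.

The variable $T_1$ is the total size of a Poisson branching process of mean $\mu$. Thus
$$\mathbb P(T_1=n)=\frac{\exp(-\mu n)(\mu n)^{n-1}}{n!}\asymp n^{-3/2}\exp\big(-n(\gamma-\log(1+\gamma))\big).\tag{21}$$
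The probability $\zeta=\mathbb P(T_1=\infty)$ is the largest root of $1-\zeta=\exp(-\mu\zeta)$, so $\gamma\le\zeta\le2\gamma$. Considering $\gamma^2t\le1$ and $\gamma^2t>1$ separately, we find for $t\ge0$ and $s\ge1$ that
$$\mathbb P(T_1>t)\asymp\beta_t,\qquad \mathbb P(T_s>t)\le s\,\mathbb P(T_1>t/s)\ll s^{3/2}\beta_t.\tag{22}$$

We next show that, for $0\le r<s$,
$$\mathbb E\big[R_{T_r}^6;\ T_r\le I<T_s\big]\ll s^{3/2}\beta_I.\tag{23}$$
On $T_r<\infty$, put $X_h=k_{T_r+1}+\dots+k_{T_r+h}$. Conditionally on $T_r$, this is Poisson of mean $\mu h$. By convexity,
$$R_{T_r}^6\le\sum_{h\ge1}2^{-h}(1+X_h)^6.$$
For each $h$, the event in (23) implies one of the following:

- $h>I/3$, in which case $1\ll h^{1/2}\beta_I$;
- $T_r>I/3$;
- the walk restarted at time $T_r+h$ does not descend by $s+X_h$ within $I/3$ steps.

By (22) and the strong Markov property, the expectation of $(1+X_h)^6$ over that event is $O(h^8s^{3/2}\beta_I)$. Summing over $h$ proves (23).

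If $\min_{i\le I}S_i=-r$, then $T_r\le I<T_{r+1}$, and the random variable in (19) is at most $2^{-r/4}(R_0^6+R_{T_r}^6)$. Apply (23) to each term and sum over $r$ to obtain (19).

For (20), it suffices by (22) and Markov's inequality to show that
$$R_0,\qquad \sum_{i=0}^I2^{-S_i},\qquad (N_J-\mu J)^2/J$$
each have expectation $O(\beta_I)$ over the event $T_1>I$. The first is covered by (23).

For the second, use (21) and $\zeta\le0.02$ to choose an absolute $n_0$ with $\mathbb P(T_1\le n_0)\ge2/3$. Then
$$\mathbb P(T_1>i,\ S_i=s)\,(2/3)^{s+1}\le\mathbb P\big(i<T_1\le i+n_0(s+1)\big)\ll(s+1)(i+1)^{-3/2}.$$
With (22), this gives
$$\mathbb E[2^{-S_i};T_1>I]\ll\sum_{s\ge0}(3/4)^s(s+1)^{5/2}(i+1)^{-3/2}\beta_{I-i}\ll(i+1)^{-3/2}\beta_{I-i}.$$
Splitting at $i=I/2$ shows that the sum over $0\le i\le I$ is $O(\beta_I)$.

For the third, stop the martingale $N_i-\mu i$ at $\min(T_1,I)$. This gives
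$$\mathbb E[(N_I-\mu I)^2;T_1>I]\le\mu\,\mathbb E\min(T_1,I)\ll I\beta_I.$$
The steps after time $I$ are independent of this event and contribute $O(J\beta_I)$. ∎

## 8. Proof of Theorem 2

Put
$$W=\log z',\qquad \Delta=\log(z/y),\qquad \kappa=\frac{1+\gamma}{\log2},\qquad B=2,\qquad I=\Big\lfloor\frac{\lambda_0}{\log 2}\Big\rfloor.$$
Then $\mu=1+\gamma$ and $\log z=\Delta W^\gamma\ge W$. The hypotheses give
$$W^{0.99}\le\Delta\le W/20,\qquad \log z\le W^{1.01},\qquad \log y\ge0.95W,\qquad \log(x/y)\ge W.$$
They also give
$$1\le I\le J,\qquad 2^I\le W/\Delta<2^{I+1},\qquad 2^{\kappa L}=\frac{W\log z}\Delta.\tag{24}$$
We must prove that $H^*(x,y,z)\asymp xW^{-Q(\kappa)}L^{-1/2}\beta_I$.

### The lower bound

With $C$ as in Lemma 3, take
$$Y=\exp(W/(10K)),\qquad Y_0=Y^{1/(3C)},\qquad k=\lfloor\kappa L\rfloor.$$
Fix a sequence in the event (20), and let $a$ be the random integer attached to its first $J$ terms. Then
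$$\log(2a_J)\ll LW^{2/3}=o(\Delta),\qquad \log(2a)\le2R_0\log Y_0+\log(2a_J)\le\log Y.$$

Let $\Pi$ be the proportion of pairs of subsets of the $N_J$ choices above $Y_J$ whose products $e,e'$ satisfy $|\log(e/e')|\le\Delta$. Two random subsets agree in the first $i$ blocks with probability $2^{-N_i}$. If they differ in block $i$, fix all the primes except one in that block at which they differ. Its logarithm must then lie in an interval of length $2\Delta$, which has probability $O(2^i\Delta/W)$. Hence
$$\mathbb E\,\Pi\ll\sum_{i=1}^I2^{-N_{i-1}}\frac{2^i\Delta}W+2^{-N_I}\ll\frac\Delta W\sum_{i=0}^I2^{-S_i}\ll\frac\Delta W.$$
Markov's inequality, Lemma 2, (11) and (20) now give a set $\mathcal A$ of regular, clean integers of this kind, each with $\Pi\ll\Delta/W$, such that
$$\sum_{a\in\mathcal A}\frac1a\gg W^{1-Q(\kappa)}L^{-1/2}\beta_I.\tag{25}$$

Fix $a\in\mathcal A$. For each power of two $M$, put
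$$\mathcal D_M=\{2de:\ d\mid a_J,\ \ e\mid a/a_J,\ \ y<eM\le\sqrt{yz}\},\qquad \xi_M=\frac{|\mathcal D_M|}{\log z}.$$
If $\mathcal D_M$ is nonempty, then $y/Y\le M\le\sqrt{yz}$, and $\sigma(\mathcal D_M)\le C_0$ by (8). For $D\in\mathcal D_M$ and $m\in(M,2M]$,
$$y<Dm+1\le4a_J\sqrt{yz}+1\le z.$$

Each divisor $e$ occurs for $\asymp\Delta$ values of $M$. Two divisors occur for the same $M$ only if they form a pair counted by $\Pi$. By (24),
$$\sum_M\xi_M\asymp\frac{2^k\Delta}{\log z}\asymp W,\qquad \sum_M\xi_M^2\ll\frac{4^k\Delta\Pi}{(\log z)^2}\ll W.$$
Cauchy–Schwarz then gives
$$\sum_M\frac{\xi_M}{1+\xi_M}\ge\frac{(\sum_M\xi_M)^2}{\sum_M(\xi_M+\xi_M^2)}\gg W.\tag{26}$$

Let $Y'=\exp(2W)$ if $\log y>3KW$, and $Y'=Y$ otherwise. Let $Y''=\exp(2W)$ if $\log(x/y)>3KW$, and $Y''=Y$ otherwise. For each $M$ with $\mathcal D_M\neq\emptyset$, we count integers $n=2amm'$ as follows.

- Since $M\ge(Y')^K$, Lemma 1 gives $\gg (M/W)\,\xi_M/(1+\xi_M)$ choices of $m\in(M,2M]$ with $P^-(m)>Y'$ and $Dm+1$ prime for some $D\in\mathcal D_M$.
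- Since $x/(4aM)\ge2Y''$, there are $\gg x/(aMW)$ choices of $m'\le x/(4aM)$ with $P^-(m')>Y''$.

Every such $n$ is counted by $H^*(x,y,z)$. We check that it arises $O(1)$ times. First, $2a$ is the part of $n$ composed of primes $\le Y$. There are then three cases.

- If $\log y>3KW$, then $z'=x/y$ and $m'\le xY/y\le\exp(2W)<P^-(m)$. So $n$ determines $m$.
- If $\log(x/y)>3KW$, then $z'=z$ and $m\le2z\le\exp(2W)<P^-(m')$. So $n$ determines $m'$.
- Otherwise $\log x\le6KW$, so $n$ has $O(1)$ prime factors above $Y$.

By (25) and (26),
$$H^*(x,y,z)\gg\sum_{a\in\mathcal A}\frac x{aW^2}\sum_M\frac{\xi_M}{1+\xi_M}\gg xW^{-Q(\kappa)}L^{-1/2}\beta_I.$$

### The upper bound

Discard the integers $n\le x/W$, those whose squarefull part exceeds $W^2$, and those with more than $10L$ distinct prime factors $\le\exp(2W)$. The last set has size at most $2^{-10L}x\prod_{p\le\exp(2W)}(1+1/p)$. In total we discard $O(x/W)$ integers, which is acceptable.

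For each remaining $n$,
$$d\mid n,\quad P^+(d)\le t\le\exp(2W)\quad\Longrightarrow\quad\log d\le10L\log t+2L.\tag{27}$$
We count the remaining $n$ in each dyadic range $(X/2,X]$ with $x/W\le X\le x$.

**Factorization.** Write $n=d_1d_2$ with $d_1=p-1$ and $p\in(y,z]$. Then
$$y/2<d_1<z,\qquad X/(2z)<d_2<2X/y.$$
So each $\log d_j$ lies in a fixed interval $\mathcal I_j$ of length $2\Delta$. Both logarithms are at least $W/2$, and the smaller is at most $2W$.

Let $q=\min(P^+(d_1),P^+(d_2))=P^+(d_j)$. By (27), $W/L\ll\log q\le2W$. Thus $q^2\nmid n$, and we can write
$$n=aqb,\qquad P^+(a)<q<P^-(b),\qquad b>q,\qquad d_j=qe\ \text{ with }e\mid a.$$
Choose the integer $v\ge0$ for which $V=2^{1-v}W$ satisfies $V/2<\log q\le V$. Put $R=1+(\log a)/V$. Since $aq\ge d_j$,
$$W/V\le2R,\qquad 2^v\le4R.\tag{28}$$
Fix $X$ and $v$, and let $H(a)$ be the number of $n$ arising from a given $a$.

**Two bounds for $H(a)$.** Put
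$$\mathcal L(a)=\operatorname{meas}\bigcup_{e\mid a}[\log e,\log e+2\Delta].$$
The number $\log q$ lies in $\bigcup_{j,e}(\mathcal I_j-\log e)$. This set has measure at most $2\mathcal L(a)$, and its components have length at least $1$. So the possible $q$ have reciprocal sum $O(\mathcal L(a)/V)$. By (2),
$$H(a)\ll\frac X{aV}\cdot\frac{\mathcal L(a)}V.\tag{29}$$

For the second bound we use the primality of $d_1+1$. Fix $j$ and $e$.

If $j=1$, then $eq+1$ is prime and $\log z\ll\log d_1\le RV$. By (4), the possible $q$ have reciprocal sum $\ll(e/\varphi(e))\Delta/V^2$. By (2), each admits $O(X/(aqV))$ values of $b$.

If $j=2$, then $e'b+1$ is prime, where $e'=a/e$. Put $Z=X/(aq)\ge b>q$. We have
$$\log z\ll\log d_1\le\log a+\log Z\ll R\log Z.$$
By (3), each $q$ admits $\ll(e'/\varphi(e'))ZR/(V\log z)$ values of $b$. The possible $q$ have reciprocal sum $O(\Delta/V)$.

Sum over $j$ and $e$, and use (24) and (28). With $g(a)=f(a)2^{-\omega(a)}\ge1$, we get
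$$H(a)\ll\frac X{aV}\,f(a)\frac{R\Delta}{V\log z}\ll\frac X{aV}R^2g(a)2^{\omega(a)-\kappa L}.\tag{30}$$
Since $\mathcal L(a)\le\log a+2\Delta\ll RV$, (29) lets us replace the last factor in (30) by its minimum with $1$. Take the weighted geometric mean of that bound and (29):
$$H(a)\ll\frac X{aV}R^2g(a)\,\psi(\omega(a))\Big(\frac{\mathcal L(a)}V\Big)^{1/4},\qquad \psi(k)=\min(1,2^{k-\kappa L})^{3/4}.\tag{31}$$

**Summing over $a$.** Use the blocks of Section 4 with $\log Y_0=V$. Then $a/a_J$ is squarefree. By (27), $\log a_J\ll LW^{2/3}$, so $\log a_J\le\min(\Delta,V)$.

Extend the profile of $a$ arbitrarily to an infinite sequence of nonnegative integers. Then $R\ll R_0$. For $0\le i\le I$, (24) gives
$$\mathcal L(a)\le2^{N_i}(\log a_i+2\Delta)\ll2^{N_i}(2^{-i}VR_i+\Delta)\ll W2^{S_i}R_i.$$
Combining this with (28) and (31), we obtain
$$H(a)\ll2^{-v}\frac XW\cdot\frac{g(a)}a\,\psi(\omega(a))\cdot R_0^5\min_{0\le i\le I}(2^{S_i}R_i)^{1/4}.\tag{32}$$

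The sum of $g(p^\nu)/p^\nu$ over $\nu\ge1$ and $p$ in a block is $\log2+O(W^{-1/2})$. The corresponding sum over $p\le Y_J$ is at most $L-J\log2+O(1)$. The Poisson probability in (12) is always $O(L^{-1/2})$. So for each profile $\mathbf k$ and each $k\le10L$,
$$\sum_{\substack{a\text{ has profile }\mathbf k\\ \omega(a)=k}}\frac{g(a)}a\ll\kappa^{-k}W^\kappa L^{-1/2}w(\mathbf k).$$

Average (32) over Poisson extensions of the profile, sum over $a$, and apply (19). This gives
$$\sum_aH(a)\ll2^{-v}XW^{\kappa-1}L^{-1/2}\beta_I\sum_{k\ge0}\kappa^{-k}\psi(k).$$
Since $1.44<\kappa<1.46<2^{3/4}$, the last sum is $O(\kappa^{-\kappa L})$. Also $W^{\kappa-1}\kappa^{-\kappa L}=W^{-Q(\kappa)}$. Summing over $v$ and the dyadic ranges yields
$$H^*(x,y,z)\ll xW^{-Q(\kappa)}L^{-1/2}\beta_I.$$
This completes the proof of Theorem 2. ∎
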